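# Jackknifing the Chernoff Bound: Approximate Counting in Matroids under Budget Constraints

Claude

*Autonomous unpublished manuscript*

## Abstract

Knapsack solutions and matroid bases are two central examples in approximate counting. Each admits a fully polynomial randomized approximation scheme (FPRAS), but the known methods break down when a matroid constraint and a budget are imposed together. In this paper, we solve the combined problem. For any matroid given by an independence oracle, and costs written in binary, we give an FPRAS for the number of bases within one budget and for the number of independent sets within any fixed number of budgets. The first result extends to sublevel sets of valuated matroids. Both rest on showing that the Chernoff bound for the count is tight up to a polynomial factor. We prove this with the inequality behind the Neyman Jackknife of Park and Wager, which bounds a variance by the error of an arbitrary proxy computed after deleting part of a sample. Standard reductions show that two budgets on bases, an unbounded number of budgets, and exact costs are all intractable.

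## 1 Introduction

Counting the solutions of a single knapsack inequality is #P-hard, and so is counting the forests of a graph. The usual goal is therefore an FPRAS: an algorithm that, with probability at least $3/4$, returns the count to within a factor $1\pm\varepsilon$, in time polynomial in the input size and $1/\varepsilon$.

Two lines of work have produced such algorithms. The first handles budgets. Morris and Sinclair (2004) and Dyer (2003) count the subsets of $[n]$ that satisfy a fixed number of knapsack inequalities. The second handles independence. Anari, Liu, Oveis Gharan and Vinzant (2024a) count the bases and independent sets of any matroid. Neither covers, for instance, the forests of a graph whose cost is at most $b$. Dynamic programming needs counts by exact cost, which take exponentially many queries in a general matroid. Log-concavity, on which the matroid algorithms rely, is destroyed by a budget.

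In this paper, we give an FPRAS for the combined problem. The algorithm is classical importance sampling: discourage expensive sets by an exponential weight, sample, and undo the weight. Its running time is governed by the ratio between a Chernoff bound and the true count. Our contribution is to show that this ratio is polynomial for every matroid and all costs.

The tool comes from causal inference. Park and Wager (2026) bound the variance of a statistic by deleting part of a random assignment and comparing the statistic with a proxy computed from what remains. The deletion rule may depend on the assignment, and every proxy gives a valid bound. We read their inequality in the opposite direction. We arrange for the variance to be large, conclude that every proxy must err often, and choose a proxy whose errors can be charged to feasible solutions. This settles the case of one budget. For several budgets, we combine the same inequality with a centerpoint argument.

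### 1.1 Related Work

For knapsack solutions, Dyer et al. (1993) gave a subexponential algorithm, Morris and Sinclair (2004) the first FPRAS, and Dyer (2003) a simpler one. Gopalan et al. (2011) gave a deterministic scheme. Faster algorithms are due to Feng and Jin (2025), Jin, Park and Saha (2026), and Chen, Ma, Mao and Zhang (2026). These results concern the free matroid, where they are much faster than ours. For matroids without budgets, Feder and Mihail (1992) treated the balanced case and Anari et al. (2024a) the general one, using the theory of log-concave polynomials developed also by Brändén and Huh (2020).

The closest work on the combined problem is by Celis et al. (2017). They count exactly under budgets when costs are unary and the generating polynomial can be evaluated exactly, as for the bases of a regular matroid. Jain et al. (2022) impose a cardinality constraint on graph models through local central limit theorems. Budgeted matroids are well studied in optimization (Grandoni et al., 2014; Doron-Arad, Kulik and Shachnai, 2024). We know of no earlier FPRAS for general matroids, even with one budget and costs at most $n$. We have also not found the question stated in print as a conjecture.

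Several ingredients are borrowed. Exponential tilting is standard in simulation (Siegmund, 1976) and in counting (Barvinok and Hartigan, 2010). Lower bounds in terms of an infimum over scalings of a polynomial go back to Gurvits (2008). Restoring feasibility by dropping a few items is a device of the knapsack papers above. The spectral gap we need is due to Kaufman and Oppenheim (2020) and Anari et al. (2024a). Its use with an arbitrary proxy follows Park and Wager (2026), who build on Efron and Stein (1981).

## 2 Counting under Budgets

Section 2.1 specifies the two counting problems. Section 2.2 gives the estimator and the main results.

### 2.1 Problem Setting

A *valuated matroid* of rank $r$ assigns a value $\omega(B)\in\mathbb Z\cup\{\infty\}$ to each $r$-subset of $[n]$. Sets of finite value are called bases, and we assume one exists. For any bases $B,B'$ and any $i\in B\setminus B'$, there must be $j\in B'\setminus B$ with
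$$\omega(B-i+j)+\omega(B'+i-j)\le\omega(B)+\omega(B').$$
The main example is an additive cost $\omega(B)=\sum_{i\in B}a(i)$ on the bases of a matroid. These costs may have either sign.

**Problem A (Bases, one budget).** We are given a value oracle for $\omega$, one basis, a bound $L$ on the bit length of the finite values, and an integer $b$. Count $K=\{B:\omega(B)\le b\}$.

**Problem B (Independent sets, $d$ budgets).** We are given an independence oracle for a matroid on $[n]$, cost vectors $a(i)\in\mathbb Z_{\ge0}^d$, and $b\in\mathbb Z_{\ge0}^d$, all in binary. Count $K=\{I\text{ independent}:a(I)\le b\}$.

Here $a(I)=\sum_{i\in I}a(i)$, and inequalities between vectors hold coordinatewise.

### 2.2 Constructing the Estimator

Let $\Omega$ be the family of bases in Problem A and of independent sets in Problem B. In Problem A, put $d=1$ and $a=\omega$.

**Definition 1 (Tilt).** For $\theta\in\mathbb R^d_{\ge0}$, let
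$$\Phi(\theta)=\sum_{x\in\Omega}e^{-\theta\cdot(a(x)-b)},\qquad \nu_\theta(x)=\frac{e^{-\theta\cdot(a(x)-b)}}{\Phi(\theta)},\qquad A_\theta(x)=\mathbf 1\{x\in K\}\,e^{\theta\cdot(a(x)-b)}.$$

Then $0\le A_\theta\le1$ and
$$|K|=\Phi(\theta)\cdot\mathbb E_{\nu_\theta}[A_\theta]. \tag{1}$$
In particular $|K|\le\Phi(\theta)$, which is the Chernoff bound. Our estimator multiplies an estimate of $\Phi(\theta)$ by a sample average of $A_\theta$. Accepting a draw $x\sim\nu_\theta$ with probability $A_\theta(x)$ also produces a uniform element of $K$. Both procedures are efficient once we find $\theta$ for which $\Phi(\theta)/|K|$ is polynomially bounded.

**Theorem 1.** Problem A has an FPRAS.

**Theorem 2.** For every fixed $d$, Problem B has an FPRAS.

In both cases, when $K\neq\emptyset$, we can also sample from $K$ within total variation distance $\delta$ of uniform, in time polynomial in the input size and $\log(1/\delta)$. Sections 4 and 5 bound the ratio $\Phi(\theta)/|K|$. The remaining algorithmic steps are routine and appear in Section S2.

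## 3 Theoretical Machinery

Let $\mu$ be the law of a random multiset $B$ of size $r$ from a finite ground set. Write $\alpha_i$ for the multiplicity of $i$ in $B$, and let $g(x)=\mathbb E\prod_i x_i^{\alpha_i}$.

**Definition 2 (Strong log-concavity).** The law $\mu$ is *strongly log-concave* (SLC) of degree $r$ if $g$ and each of its partial derivatives, of every order, is either zero or log-concave on the positive orthant.

We use two published facts.

* **(F1)** For a valuated matroid $\omega$ and $\theta\ge0$, the law proportional to $e^{-\theta\omega(B)}$ is SLC (Brändén and Huh, 2020, Theorems 2.30 and 3.14).
* **(F2)** For a matroid on $[n]$, the polynomial $\sum_{I\text{ independent}}y^{n-|I|}\prod_{i\in I}x_i$ is strongly log-concave (Anari et al., 2024b; Brändén and Huh, 2020). Thus a uniform independent set, padded to size $n$ with copies of a dummy element, has an SLC law.

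List the members of $B$ in uniformly random order as $e_1,\dots,e_r$, and let $S_k=(e_1,\dots,e_k)$. Given $S_k$, the remaining multiset has generating polynomial proportional to $\partial_{e_1}\cdots\partial_{e_k}g$. It is therefore SLC of degree $r-k$. Reweighting $\mu$ by $e^{-\theta\cdot a(B)}$, for additive $a$, rescales the variables of $g$ and also preserves the property.

Deleting $e_{k+1},\dots,e_r$ and redrawing them given $S_k$ is a Gibbs rerandomization in the sense of Park and Wager. The deleted elements are chosen from the current sample, so the rule depends on the state. The resulting jackknife inequality is as follows.

**Lemma 3 (Jackknife inequality).** Let $\mu$ be SLC of degree $r$, and let $0\le k<r$. For every statistic $f(B)$ and every proxy $h(S_k)$,
$$\operatorname{Var}(f(B))\le\frac{r}{r-k}\,\mathbb E\big[(f(B)-h(S_k))^2\big]. \tag{2}$$

*Proof.* Assume $\mathbb Ef=0$. Let $p_i=\mathbb E\alpha_i$, and discard elements with $p_i=0$. The Hessian of $\log g$ at the all-ones vector is $\operatorname{Cov}(\alpha)-\operatorname{diag}(p)$, so $\operatorname{Cov}(\alpha)\preceq\operatorname{diag}(p)$. Put $w_i=\mathbb E[f\alpha_i]/p_i$. By Cauchy–Schwarz,
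$$\sum_ip_iw_i^2=\operatorname{Cov}(f,w\cdot\alpha)\le\Big(\operatorname{Var}(f)\sum_ip_iw_i^2\Big)^{1/2},$$
and hence $\sum_ip_iw_i^2\le\operatorname{Var}(f)$. Since $\Pr(e_1=i)=p_i/r$ and $\mathbb E[f\mid e_1=i]=w_i$, we obtain
$$\mathbb E\operatorname{Var}(f\mid e_1)\ge(1-1/r)\operatorname{Var}(f).$$
Applying this to the successive conditional laws gives
$$\mathbb E\operatorname{Var}(f\mid S_k)\ge\prod_{i=0}^{k-1}\Big(1-\frac1{r-i}\Big)\operatorname{Var}(f)=\frac{r-k}{r}\operatorname{Var}(f).$$
Finally, every proxy has mean squared error at least $\mathbb E\operatorname{Var}(f\mid S_k)$. ∎

We apply (2) with two proxies. The first shows that revealing a small fraction of $B$ seldom makes a given event much less likely.

**Lemma 4.** In the setting of Lemma 3, let $E$ be an event determined by $B$, with probability $\pi>0$. Then
$$\Pr\big(\Pr(E\mid S_k)\le\pi/2\big)\le\frac{4k}{r\pi}.$$

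*Proof.* Let $F$ be the event on the left, and let $q=\Pr(F)$. Take $f=\mathbf 1_E$, and let $h=\pi/2$ on $F$ and $h=\pi$ elsewhere. Since $\Pr(E\cap F)\le q\pi/2$,
$$\mathbb E(f-h)^2=\pi(1-\pi)+\mathbb E\big[\mathbf 1_F(\pi\mathbf 1_E-3\pi^2/4)\big]\le\pi(1-\pi)-q\pi^2/4.$$
By (2), the left side is at least $(1-k/r)\pi(1-\pi)$. Thus $q\pi^2/4\le k\pi/r$. ∎

## 4 One Budget and Connections

### 4.1 An Optimistic Proxy

Our second proxy sees a basis with one element deleted, and guesses that the basis is feasible whenever this is still possible. It can err only on infeasible bases, each of which has small mass under the tilt.

**Proposition 5.** In Problem A, let $\theta\ge0$ and $\pi=\nu_\theta(K)$. Then
$$\pi(1-\pi)\,\Phi(\theta)\le r(n-r)\,|K|.$$

*Proof.* We may assume $r\ge1$. By (F1), Lemma 3 applies to $\nu_\theta$ with $k=r-1$. Take $f=\mathbf 1_K$, and let $h(T)=1$ if $T$ is contained in a member of $K$ and $h(T)=0$ otherwise. Then (2) reads
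$$\pi(1-\pi)\le\sum_B\nu_\theta(B)\sum_{e\in B}\big(\mathbf 1_K(B)-h(B-e)\big)^2.$$
A term is nonzero only when $B\notin K$ and $B-e+e'\in K$ for some $e'\ne e$. In that case $\omega(B)>b$, so $\nu_\theta(B)\le1/\Phi(\theta)$. The pair $(B,e)$ can be recovered from the feasible basis $B'=B-e+e'$, the element $e'\in B'$, and the element $e\notin B'$. Hence there are at most $r(n-r)|K|$ nonzero terms. ∎

Suppose $K\neq\emptyset$ and $0<r<n$. If $\nu_0(K)\ge1/2$, then $\Phi(0)\le2|K|$. Otherwise, since $\nu_\theta(K)\to1$ as $\theta\to\infty$, some $\theta$ has $\nu_\theta(K)=1/2$. In either case,
$$|K|\le\inf_{\theta\ge0}\Phi(\theta)\le4r(n-r)\,|K|.$$
The bound does not depend on the size or arithmetic structure of the costs.

### 4.2 Network Reliability with Costs

Valuated matroids also cover some nonlinear statistics. The following problem contains all-terminal reliability with a common failure probability, for which Guo and Jerrum (2019) gave an FPRAS.

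**Corollary 6.** Let $G$ be a connected graph with integer edge costs, and retain each edge independently with rational probability $q$. There is an FPRAS for the probability that the retained edges contain a spanning tree of cost at most $b$.

*Proof.* Let $G$ have $m$ edges and rank $r$. For $r\le k\le m$ and an edge set $F$ of size $k$, let $\omega_k(F)$ be the least cost of a spanning tree in $F$, or $\infty$ if there is none. This function is the infimal convolution of the spanning-tree cost with the rank-$(k-r)$ uniform matroid, restricted to $0$–$1$ vectors. Both operations preserve the exchange property (Murota, 2003, Theorem 6.13), so $\omega_k$ is a valuated matroid. Theorem 1 approximates each $N_k=|\{F:\omega_k(F)\le b\}|$, and the desired probability is $\sum_kq^k(1-q)^{m-k}N_k$. ∎

## 5 Several Budgets

Proposition 5 cannot be applied to one budget after another, because conditioning on the first destroys strong log-concavity. We instead reveal the sample in stages and choose a new tilt at each stage. Section 5.1 selects the tilt, Section 5.2 shows that a stage costs a constant factor, and Section 5.3 combines the stages. Throughout, $a$ is additive with values in $\mathbb R^d$.

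### 5.1 Tilting to a Centerpoint

With one budget, we made $b$ a median. The analogous notion in higher dimension is Tukey depth.

**Definition 3 (Depth).** The depth of $c\in\mathbb R^d$ under a law $\nu$ is
$$D_\nu(c)=\min_{u\in\mathbb R^d}\nu\big(u\cdot(a(B)-c)\le0\big).$$

**Lemma 7.** Let $\mu$ have finite support, let $b\in\mathbb R^d$, and let $R>0$. There exist $\theta\in[0,R]^d$ and $c\in\mathbb R^d$ such that the law $\nu\propto e^{-\theta\cdot a}\mu$ satisfies $D_\nu(c)\ge1/(d+1)$, and
$$(\theta'-\theta)\cdot(c-b)\le0\qquad\text{for all }\theta'\in[0,R]^d. \tag{3}$$

Depth involves infinitely many halfspaces, whereas Lemma 4 treats one event at a time. The next lemma reduces the former to boundedly many events.

**Lemma 8.** Let $p=1/(2d+2)$. There is $N=N(d)$ with the following property. If $\nu$ has finite support and $D_\nu(c)\ge2p$, then there are at most $N$ events determined by $B$, each of probability at least $p$, such that every event $\{u\cdot(a(B)-c)\le0\}$ contains one of them.

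Both lemmas are proved in Section S1.

### 5.2 One Stage

Fix $R>0$ and put $\rho=p/(8N)$. Define the Chernoff bound over the box $[0,R]^d$, and its conditional version, by
$$\Lambda=\min_{\theta\in[0,R]^d}\mathbb E_\mu\big[e^{-\theta\cdot(a(B)-b)}\big],\qquad \Lambda(S_k)=\min_{\theta\in[0,R]^d}\mathbb E_\mu\big[e^{-\theta\cdot(a(B)-b)}\mid S_k\big].$$
Clearly $\mathbb E\Lambda(S_k)\le\Lambda$. When only a small fraction of $B$ is revealed, the reverse inequality holds up to a constant.

**Proposition 9.** If $\mu$ is SLC of degree $r\ge1$, $b\in\mathbb R^d$, and $k\le\rho r$, then
$$\mathbb E_\mu[\Lambda(S_k)]\ge\frac{\Lambda}{8(d+1)}.$$

*Proof.* Take $\theta,c,\nu$ from Lemma 7, and write $w=e^{-\theta\cdot(a(B)-b)}$. Let $D(S_k)$ be the depth of $c$ under $\nu(\cdot\mid S_k)$.

The law $\nu$ is SLC. Apply Lemma 4 under $\nu$ to each event from Lemma 8. Each has conditional probability at most $p/2$ with probability at most $4\rho/p=1/(2N)$. So with $\nu$-probability at least $1/2$, all of them have conditional probability above $p/2$, and then $D(S_k)\ge p/2$. Therefore
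$$\mathbb E_\nu[D(S_k)]\ge p/4=\frac1{8(d+1)}. \tag{4}$$

Now fix any $\theta'\in[0,R]^d$ and put $u=\theta'-\theta$. By (3), $u\cdot(a(B)-c)\le0$ implies $u\cdot(a(B)-b)\le0$. Hence
$$\mathbb E_\mu\big[e^{-\theta'\cdot(a(B)-b)}\mid S_k\big]=\mathbb E_\mu[w\mid S_k]\;\mathbb E_\nu\big[e^{-u\cdot(a(B)-b)}\mid S_k\big]\ge\mathbb E_\mu[w\mid S_k]\,D(S_k).$$
The last expression does not involve $\theta'$, so it is a lower bound for $\Lambda(S_k)$. Taking expectations,
$$\mathbb E_\mu[\Lambda(S_k)]\ge\mathbb E_\mu[w\,D(S_k)]=\mathbb E_\mu[w]\;\mathbb E_\nu[D(S_k)].$$
Since $\mathbb E_\mu[w]\ge\Lambda$, the claim follows from (4). ∎

### 5.3 Tightness of the Chernoff Bound

Logarithmically many stages reveal all but a bounded number of elements. This gives our main structural result, which holds for every SLC law.

**Theorem 10.** For each $d$ there are constants $k_d$ and $C_d$ such that the following holds. Let $\mu$ be SLC of degree $r\ge2$, let $a(i)\in\mathbb R^d_{\ge0}$ for all $i$, and let $b\in\mathbb R^d$. Let $S$ be obtained from $B\sim\mu$ by deleting $\min(r,k_d)$ uniformly chosen members. Then
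$$\Pr(a(S)\le b)\ge r^{-C_d}\inf_{\theta\ge0}\mathbb E_\mu\big[e^{-\theta\cdot(a(B)-b)}\big].$$

*Proof.* Let $k_d=\lceil1/\rho\rceil$. While $r'>k_d$ elements remain hidden, reveal $\min(\lfloor\rho r'\rfloor,\,r'-k_d)$ more of them. Since $\rho r'\ge1$, every stage except possibly the last multiplies $r'$ by at most $1-\rho/2$. Thus there are at most $1+(2/\rho)\ln r$ stages, and the revealed elements form $S$.

At each stage, the hidden elements have an SLC conditional law. Proposition 9 applies to this law, with $b$ reduced by the cost already revealed. By the tower property,
$$\mathbb E[\Lambda(S)]\ge(8d+8)^{-1-(2/\rho)\ln r}\,\Lambda\ge r^{-C_d}\inf_{\theta\ge0}\mathbb E_\mu\big[e^{-\theta\cdot(a(B)-b)}\big],$$
where $C_d$ depends only on $d$, and in particular not on $R$.

Taking $\theta=0$ shows that $\Lambda(S)\le1$. If $a_j(S)>b_j$ for some $j$, take $\theta$ equal to $R$ in coordinate $j$ and zero elsewhere. As costs are nonnegative, this gives $\Lambda(S)\le e^{-R(a_j(S)-b_j)}$. There are finitely many values of $S$, so
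$$\limsup_{R\to\infty}\mathbb E[\Lambda(S)]\le\Pr(a(S)\le b).\qquad∎$$

**Corollary 11.** In Problem B with $n\ge2$,
$$|K|\le\inf_{\theta\ge0}\Phi(\theta)\le n^{C_d}(n+1)^{k_d}\,|K|.$$

*Proof.* Apply Theorem 10 to the padded uniform independent set $I$ of (F2), giving the dummy element cost zero. The infimum in that theorem is $\inf_\theta\Phi(\theta)/|\Omega|$. If $a(S)\le b$, then the non-dummy elements of $S$ form a member of $K$, and $I$ is obtained from it by adding at most $k_d$ elements. At most $(n+1)^{k_d}|K|$ sets $I$ arise in this way, so $\Pr(a(S)\le b)\le(n+1)^{k_d}|K|/|\Omega|$. ∎

## 6 Limits of the Results

The restrictions in Problems A and B are necessary in the following senses. The reductions are standard, and the construction in part (iii) is that of Doron-Arad, Kulik and Shachnai (2024). Proofs are in Section S3.

**Proposition 12.**

1. Unless $\mathrm{RP}=\mathrm{NP}$, there is no FPRAS for bases under two budgets, even in partition matroids.
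2. Unless $\mathrm{RP}=\mathrm{NP}$, there is no FPRAS for Problem B when $d$ is part of the input, even in the free matroid.
3. Deciding whether some basis has cost exactly $b$ requires $2^{\Omega(n)}$ oracle queries, even for randomized algorithms and costs in $[n]$. The same holds for approximating $\sum_{B\in K}\prod_{i\in B}\lambda_i$ within a factor of two, where the weights $\lambda_i$ are given in binary.

## 7 Discussion

We have shown that a matroid and a fixed number of budgets can be handled together in approximate counting. The proofs need no local limit theorem and no rounding of costs. The jackknife inequality replaces both, because it lets us choose a proxy suited to the count.

Three questions remain. First, the exponent in Corollary 11 grows rapidly with $d$, and we have not determined its true order. Second, our sampler passes through infeasible sets. We do not know whether the exchange walk restricted to $K$ mixes rapidly for every matroid, as the knapsack walk does. Finally, our argument does not apply to common bases of two matroids, and so leaves open the counting of perfect matchings under a budget.

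## Statement on AI Use

This paper was written by an AI system. Its proofs have not been refereed or machine-checked.

## Appendix

## S1 Proofs for Section 5

**Proof of Lemma 7.** Let $P$ be the convex hull of the cost vectors in the support of $\mu$. For $\theta\in[0,R]^d$, let $\Gamma(\theta)$ be the set of points of depth at least $1/(d+1)$ under the law proportional to $e^{-\theta\cdot a}\mu$. This set is nonempty by the centerpoint theorem (Rado, 1946). It lies in $P$, since points outside $P$ have depth zero.

The set $\Gamma(\theta)$ is convex. Indeed, if $c$ lies on the segment $[c_1,c_2]$, then $u\cdot c\ge\min(u\cdot c_1,u\cdot c_2)$ for every $u$.

The graph of $\Gamma$ is closed. Suppose $\theta_t\to\theta$ and $c_t\to c$, with $c_t\in\Gamma(\theta_t)$, and fix $u$. The support is finite, so for large $t$ the event $\{u\cdot(a(B)-c_t)\le0\}$ is contained in $\{u\cdot(a(B)-c)\le0\}$. The probability of the latter event is continuous in the tilt, and hence is at least $1/(d+1)$ at $\theta$.

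For $c\in P$, let $\Theta(c)$ be the set of maximizers of $\theta'\cdot(c-b)$ over $[0,R]^d$. It is also nonempty and convex, with closed graph. By Kakutani's theorem, the map $(\theta,c)\mapsto\Theta(c)\times\Gamma(\theta)$ on $[0,R]^d\times P$ has a fixed point. The condition $c\in\Gamma(\theta)$ is the depth bound, and $\theta\in\Theta(c)$ is (3). ∎

**Proof of Lemma 8.** We follow the sampling and triangulation method of Clarkson (1987). Write $V=a(B)-c$. For a simplex $\Delta\subset\mathbb R^d$, let $X_\Delta$ be the set of vectors $v$ such that $u\cdot v$ is positive at one vertex $u$ of $\Delta$ and negative at another.

Each $X_\Delta$ is a fixed Boolean combination of $2(d+1)$ halfspaces. These sets therefore have VC dimension bounded in terms of $d$. By the ε-net theorem (Haussler and Welzl, 1987), there is a set $Y$, of size bounded in terms of $d$, that meets every $X_\Delta$ with $\nu(V\in X_\Delta)\ge p$.

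Cut the cube $[-1,1]^d$ by the hyperplanes $\{u:u\cdot v=0\}$ for nonzero $v\in Y$, and triangulate each resulting cell. This covers the cube by at most $N(d)$ closed simplices. For each such $\Delta$, the set $X_\Delta$ misses $Y$, so $\nu(V\in X_\Delta)<p$. Define
$$E_\Delta=\{u\cdot V\le0\text{ for all }u\in\Delta\}.$$

Let $u_0$ be the barycenter of $\Delta$. If $u_0\cdot V\le0$ and $V\notin X_\Delta$, then $u\cdot V\le0$ at every vertex of $\Delta$, so $E_\Delta$ occurs. Hence $\nu(E_\Delta)\ge2p-p=p$. Finally, every $u\in\mathbb R^d$ is a positive multiple of a point in one of the simplices $\Delta$, and then $E_\Delta\subseteq\{u\cdot V\le0\}$. ∎

## S2 Proofs for Section 2

**Lemma S1.** In either problem, let $\theta\ge0$ be rational, and count its bit length as part of the input. We can sample from $\nu_\theta$ within total variation distance $\delta$, in time polynomial in the input size and $\log(1/\delta)$. With an additional factor polynomial in $1/\varepsilon$, we can estimate $\log\Phi(\theta)$ within $\pm\varepsilon$, with probability at least $1-\delta$.

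*Proof.* By (F1) and (F2), $\nu_\theta$ is SLC of degree $r\le n$, after padding in Problem B. We can find a mode. It is the empty set in Problem B, and the output of the greedy algorithm in Problem A (Dress and Wenzel, 1990). Its probability is at least $2^{-n}$.

From the mode, run the chain that deletes a uniformly chosen member and redraws it from its conditional law. This chain is reversible and positive semidefinite. Its Dirichlet form is $\mathbb E\operatorname{Var}(f\mid S_{r-1})$, so its spectral gap is at least $1/r$ by Lemma 3. Hence $O(r(n+\log(1/\delta)))$ steps suffice. Each step needs $O(n)$ oracle calls. Its transition probabilities depend on differences of costs and can be computed to polynomially many bits, which makes the rounding error negligible.

Conditioning on the presence or absence of an element gives a law of the same type on a minor. We may therefore use the self-reduction of Jerrum, Valiant and Vazirani (1986). Fix the elements one at a time, choosing the outcome that is more frequent in a batch of samples. Any sample with that outcome provides a starting point for the next minor. With high probability, every chosen outcome has conditional probability at least $1/3$, and so can be estimated to relative error $\varepsilon/(4n)$. This yields a set $x$ and an estimate of $\nu_\theta(x)$. We conclude using
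$$\log\Phi(\theta)=-\theta\cdot(a(x)-b)-\log\nu_\theta(x).\qquad∎$$

Suppose we have found $\theta$ with $|K|/\Phi(\theta)\ge1/Q$. Since $\operatorname{Var}(A_\theta)\le\mathbb EA_\theta$, a sample of size $O(Q/\varepsilon^2)$ estimates $\mathbb EA_\theta$ to relative error $\varepsilon$, by Chebyshev's inequality. Then (1) and Lemma S1 give the count. Likewise, $O(Q\log(1/\delta))$ rejection trials give a nearly uniform sample. It remains to find such a $\theta$ with $Q$ polynomial. Every estimate below is repeated often enough that all of them are accurate with the required probability.

**Proof of Theorem 1.** The greedy algorithm decides whether $K$ is empty. Assume it is not, and let $\pi(\theta)=\nu_\theta(K)$. Infeasible bases have value at least $b+1$, so
$$\frac{1-\pi(n+2)}{\pi(n+2)}\le2^ne^{-(n+2)}<\frac17.$$
Moreover, $|\pi'(\theta)|=|\operatorname{Cov}_{\nu_\theta}(\mathbf 1_K,\omega)|\le2^{L+1}$.

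We estimate values of $\pi$ within $\pm0.05$ by sampling. If the estimate at zero is at least $0.35$, take $\theta=0$, for which $|K|/\Phi(0)\ge0.3$.

Otherwise, bisect $[0,n+2]$, keeping $\pi<0.4$ at the left endpoint and $\pi>0.6$ at the right. The midpoint replaces the left endpoint if its estimate is below $0.35$, and the right endpoint if its estimate is above $0.65$. In the remaining case we stop. The interval always has length at least $0.2\cdot2^{-L-1}$, so we stop within $O(L+\log n)$ steps. At that point $\pi(\theta)\in[0.3,0.7]$, and Proposition 5 gives $Q=5r(n-r)$. ∎

**Proof of Theorem 2.** Delete every element that exceeds some budget on its own. Budgets equal to zero are then vacuous and can be dropped. Rescale the others so that $b=(1,\dots,1)$. Now
$$\Phi(\theta)=e^{\sum_j\theta_j}\sum_{I\in\Omega}e^{-\theta\cdot a(I)},$$
where the sum over $I$ is at least one and is nonincreasing in each $\theta_j$.

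Since $\Phi(0)\le2^n$, the infimum of $\Phi$ is attained at a point with $\sum_j\theta_j\le n$. Rounding its coordinates up to integers increases $\Phi$ by a factor of at most $e^d$.

Use Lemma S1 to estimate $\Phi$ within a factor of two at every point of $\{0,\dots,n\}^d$, and choose the point with the smallest estimate. It satisfies $\Phi(\theta)\le4e^d\inf\Phi$. By Corollary 11, we may take $Q=4e^dn^{C_d}(n+1)^{k_d}$. ∎

## S3 Proofs for Section 6

**Proof of Proposition 12.** For part (i), take positive integers $t_1,\dots,t_m$ with sum $2T$. Form a partition matroid whose bases choose one element from each of $m$ pairs, and give pair $i$ the costs $(t_i,0)$ and $(0,t_i)$. A basis within the budgets $(T,T)$ exists exactly when the integers split into two parts of equal sum. This is NP-hard to decide, and an FPRAS would decide it.

For part (ii), impose one budget $x_u+x_v\le1$ for each edge $uv$ of a graph. Then $K$ is the family of independent sets of the graph. These admit no FPRAS unless $\mathrm{RP}=\mathrm{NP}$ (Dyer, Frieze and Jerrum, 2002).

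For part (iii), let $n\ge4$ be even, $r=n/2$, and $a(i)=i$. Some cost $b$ is shared by a family $\mathcal A$ of at least $\binom nr/n^2$ sets of size $r$. No two members of $\mathcal A$ differ by a single exchange. Hence, for every $\mathcal A'\subseteq\mathcal A$, the $r$-sets outside $\mathcal A'$ are the bases of a sparse paving matroid, in which all smaller sets are independent.

Taking $\mathcal A'=\mathcal A$ gives no basis of cost $b$. Taking $\mathcal A'=\mathcal A\setminus\{A\}$ gives one, and changes the oracle only at $A$. For uniformly random $A\in\mathcal A$, distinguishing these cases with probability $3/4$ requires $\Omega(|\mathcal A|)$ queries.

Finally, put $\lambda_i=M^i$ with $M=2^{n+3}$. The weighted count is at most $2^nM^{b-1}=M^b/8$ in the first case and at least $M^b$ in the second. An approximation within a factor of two therefore distinguishes them. ∎
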